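# The dimension of the singular set in near-field optics and optimal transport

Claude

*Autonomous unpublished manuscript*

**Abstract.** Without a curvature condition of Ma–Trudinger–Wang type, solutions of generated Jacobian equations are known to be regular outside a closed set of measure zero. We prove that this set has dimension at most $n-\frac23$. The result applies to near-field refractors and reflectors with arbitrarily curved targets, to optimal transport with general costs, and to optimal transport on every closed Riemannian manifold. For equations of class $C^m$ with $2<m\le4$, the bound is $n-1+\frac1{m-1}$, and it is attained. We also prove that, for smooth data, a transport map which is bi-Hölder with exponent above $\frac13$ is smooth. The exponent $\frac13$ is sharp.

## 1. Introduction

### 1.1. Known results

Gutiérrez and Tournier [GT] proved that near-field parallel refractors and reflectors are $C^{1,\alpha}$ when the target satisfies a curvature condition modelled on that of Ma, Trudinger and Wang [MTW]. They also showed that, for their refractors, a horizontal screen violates this condition [GT, Remark 7.1]. Guillen and Kitagawa [GK] obtained $C^{1,\alpha}$ regularity under a weak form of the condition for generated Jacobian equations, a class introduced by Trudinger [T] that contains both near-field optics and optimal transport.

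When the curvature condition fails, transport maps can be discontinuous even for smooth densities [L]. The question is then how large the singular set can be. The best known results are the following.

* **Measure zero.** The singular set is closed and Lebesgue-null. This is due to Figalli [F1] and Figalli–Kim [FK] for the quadratic cost, to De Philippis–Figalli [DF2] for general costs and Riemannian manifolds, and to Jhaveri [J] for generated Jacobian equations. Variational proofs for optimal transport are in [GO, OPR].
* **The Euclidean quadratic cost.** De Philippis and Figalli [DF1] asked for a finer estimate. Chen, Li, Li, Liu and Wu [CLLLW] recently proved that the Hausdorff dimension is at most $n-1$ for the cost $|x-y|^2$ between smooth domains. In that setting all singularities come from the boundary of the target.

For general equations, singularities also arise in the interior. To our knowledge, no dimension bound below $n$ was known for general costs, manifolds or near-field optics.

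### 1.2. Setting

For $m=k+a$ with $k$ an integer and $0<a\le1$, write $\mathcal C^m=C^{k,a}$. Thus $C^4\subset\mathcal C^4=C^{3,1}$ locally.

Let $X,Y\subset\mathbb R^n$ be bounded open sets, and let $f\in C(\overline X)$ and $g\in C(\overline Y)$ be positive. Let $\Phi(\mathbf x,\mathbf y)$ be a continuous function of $\mathbf x=(x,u)\in\mathbb R^{n+1}$ and $\mathbf y=(y,v)\in\mathbb R^{n+1}$. A *solution* consists of functions $u\in C(\overline X)$, $v\in C(\overline Y)$ with
$$F(x,y):=\Phi(x,u(x),y,v(y))\ge0\quad\text{on }\overline X\times\overline Y,$$
together with a measure $\gamma$ on $\Gamma=\{F=0\}$ whose marginals are $f1_X\,dx$ and $g1_Y\,dy$.

If $z=(x,y)\in\Gamma$, we call $x$ and $y$ *partners* and put $\hat z=(x,u(x),y,v(y))$. Since $\Gamma$ is compact, every point of $\overline X$ or $\overline Y$ has a partner. We use three assumptions.

**(A1)** For every $z\in\Gamma$, the function $\Phi$ is $\mathcal C^m$ near $\hat z$. At $\hat z$ we have $\Phi_u>0$, $\Phi_v>0$ and $\det M\ne0$, where
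$$M=\begin{pmatrix}\Phi&\Phi_{\mathbf y}\\ \Phi_{\mathbf x}&\Phi_{\mathbf{xy}}\end{pmatrix}.$$

**(A2)** Put $p(z)=-(\Phi_x/\Phi_u)(\hat z)$ and $p^*(z)=-(\Phi_y/\Phi_v)(\hat z)$. The maps $z\mapsto(x,p(z))$ and $z\mapsto(y,p^*(z))$ are injective on $\Gamma$.

**(A3)** There is $C_0$ such that each $x_1\in\partial X$ has a unit vector $\nu$ with $\nu\cdot(x-x_1)\le C_0|x-x_1|^2$ for all $x\in X$. The same holds for $Y$.

For optimal transport, $\Phi=u+v+c(x,y)$, and (A1)–(A2) follow from the usual twist conditions and $\det c_{xy}\ne0$. For a generating function $G$, take $\Phi=u-G(x,y,v)$. Then (A1)–(A2) are the standard monotonicity, nondegeneracy and twist conditions of [GK, J], required only at contact points. Condition (A3) is the uniform exterior ball condition, which holds for convex domains and for $C^{1,1}$ domains.

A pair $(x,y)\in\Gamma$ is *regular* if there are open neighborhoods $X'\subset X$ of $x$ and $Y'\subset Y$ of $y$ such that
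$$\Gamma\cap(X'\times\overline Y)=\Gamma\cap(\overline X\times Y')$$
is the graph of a homeomorphism $T:X'\to Y'$, with $T$ and $T^{-1}$ locally Hölder of every exponent below $1$. All other pairs in $\Gamma$ are *singular*.

Let $\Sigma_X\subset X$ and $\Sigma_Y\subset Y$ consist of the points that belong to no regular pair. These sets are relatively closed, and $T:X\setminus\Sigma_X\to Y\setminus\Sigma_Y$ is a homeomorphism. We shall see that $u$ is Lipschitz with $Du=p$ almost everywhere. Hence $u\in C^{1,a}_{\rm loc}(X\setminus\Sigma_X)$ for all $a<1$.

### 1.3. New results

**Theorem 1.** *Let $2<m\le4$ and assume (A1)–(A3). Then there is $C$ such that*
$$\big|\{x\in X:\operatorname{dist}(x,\Sigma_X)<r\}\big|\le C\,r^{\frac{m-2}{m-1}}\qquad(r>0),\tag{1}$$
*and likewise for $\Sigma_Y$. In particular, both sets have finite Hausdorff measure of dimension $n-1+\frac1{m-1}$. For $m=4$ this dimension is $n-\frac23$.*

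*If $f,g$ are locally Hölder, then $u$ is $C^2$ and $T$ is a $C^1$ diffeomorphism on $X\setminus\Sigma_X$. If $\Phi,f,g$ are smooth, then $u$ and $T$ are smooth there.*

**Theorem 2.** *Let $2<m\le4$ and assume (A1)–(A2). A pair $(x_0,y_0)\in\Gamma\cap(X\times Y)$ is regular if and only if*
$$F(x,y_0)=o\big(|x-x_0|^{\frac m{m-1}}\big)\quad\text{and}\quad F(x_0,y)=o\big(|y-y_0|^{\frac m{m-1}}\big).$$
*In particular, for smooth data, a transport homeomorphism that is bi-Hölder with exponent greater than $\frac13$ is smooth.*

**Theorem 3 (sharpness).** *Let $n\ge2$. Consider optimal transport of Lebesgue measure on a bounded convex domain $X$ to itself, with a cost*
$$c(x,y)=\tfrac12|x-y|^2+\psi(x_1,y_2).$$
*Such costs satisfy both twist conditions, and $|\det c_{xy}|=1$.*

*(a) For every real $m>2$, one can choose $X$ and $\psi\in\mathcal C^m$ so that $\dim_H\Sigma_X\ge n-1+\frac1{m-1}$. If $m$ is an integer, one can take $\psi\in C^m$.*

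*(b) One can choose $X$ and $\psi\in C^\infty$ so that the optimal map and its inverse are $C^{0,1/3}$, but $\Sigma_X$ contains a hypersurface.*

Thus Theorem 1 is optimal for every $m\in(2,4]$. Moreover, the bound $n-1$ of [CLLLW] fails for general costs in every class of finite smoothness.

**Theorem 4.** *On a closed connected smooth Riemannian $n$-manifold, the optimal map for the cost $d^2/2$ between smooth positive densities is a smooth diffeomorphism between the complements of two closed sets of Hausdorff dimension at most $n-\frac23$.*

For the optical problems, fix $0<\kappa<1$ (refraction) or $\kappa=1$ (reflection), and put
$$c(Z,P)=|Z-P|+\kappa(Z_{n+1}-P_{n+1}),\qquad Z,P\in\mathbb R^{n+1}.$$
The target is $P(\overline Y)$, where $y\mapsto P(y)$ is a $C^2$ embedding of a neighborhood of $\overline Y$. Let $I$ be a compact interval.

A continuous $w:\overline X\to I$ is a *parallel refractor* (or *reflector*) if every $x_0\in X$ minimizes $x\mapsto c((x,w(x)),P(y))$ for some $y\in\overline Y$. The ray from $x_0$ is then sent to $P(y)$. This is the definition by supporting ellipsoids or paraboloids in [GT]. One may also replace "minimizes" by "maximizes" throughout. We call $w$ a *weak solution* if, for every Borel $E\subset\overline Y$, the points sent to $P(E)$ have $f$-mass $\int_{E\cap Y}g$.

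**Theorem 5.** *Let $X$ be connected, assume (A3), and let the target be disjoint from $\overline X\times I$. Suppose that every ray from $\overline X\times I$ that meets the target meets it once and transversally. Suppose also that its direction $\Lambda$ satisfies $\Lambda_{n+1}>\kappa$ for refraction, or $\Lambda_{n+1}<1$ for reflection.*

*Then every weak solution is $C^{1,a}_{\rm loc}$ for all $a<1$ outside a relatively closed set that satisfies (1) with exponent $\frac23$. It is smooth outside this set if $P,f,g$ are smooth.*

No curvature condition is imposed on the target, so flat screens are included.

Two questions are not settled here. For $C^\infty$ data, we do not know whether $n-\frac23$ can be lowered to $n-1$. Our examples are transport costs, so we do not claim sharpness within the optical or Riemannian classes.

### 1.4. Method

Take $m=4$. Outside a set of measure $C/\lambda$, both potentials are touched from above by paraboloids of opening $\lambda$. Their sections of height $h$ then have axes between $\sqrt{h/\lambda}$ and $\sqrt{h\lambda}$. In suitable coordinates, the problem differs from quadratic transport by $O(h^2\lambda^2)$ on these sections. This is negligible when $h\ll\lambda^{-2}$, which suggests regularity on a ball of radius $r\approx\lambda^{-3/2}$. The exceptional set then has measure $Cr^{2/3}$.

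There are three obstacles. The potentials are not assumed close to paraboloids. Their sections need not be convex. The sections may also be much longer than the guaranteed distance $1/\lambda$ to the boundary and to the discontinuities of $T$. Section 4 overcomes all three by constructing a pair of almost polar convex bodies.

We use affine normalization and extreme-point arguments in the manner of Caffarelli [C] and Figalli–Kim [FK]. Our coordinates are a projective variant of those in [FKM, GK]. Combining a Hessian tail bound with a regularity radius is in the spirit of [ASS].

## 2. A stability lemma

For $K\subset\mathbb R^n$, let $K^\circ=\{\eta:\xi\cdot\eta\le1\text{ for all }\xi\in K\}$. We use two classical facts; see [F2].

* (John.) Every convex body $K$ satisfies $\bar\xi+\mathcal E\subset K\subset\bar\xi+n\mathcal E$ for some point $\bar\xi$ and some ellipsoid $\mathcal E$ centered at $0$.
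* (Alexandrov, Pogorelov, Cheng–Yau.) Let $\Omega$ be open and convex with $B_a\subset\Omega\subset B_1$. There is a convex $w\in C(\overline\Omega)\cap C^\infty(\Omega)$ with $\det D^2w=1$ and $w|_{\partial\Omega}=0$. It satisfies $\|w\|_{L^\infty(\Omega)}+\|w\|_{C^3(B_{a/2})}\le C(n,a)$.

Put $\beta=1/(4n+4)$.

**Lemma 2.1.** *For $L\ge1$ there are $\delta_0,C>0$, depending on $n$ and $L$, with the following property. Let $\phi:\mathbb R^n\to[0,\infty)$ be convex and $L$-Lipschitz, with $\phi(0)=0$ and $\phi(\xi)\ge|\xi|/L-1$. Let $0<\delta\le\delta_0$, and let $\pi$ be a measure on $\overline B_L\times\overline B_L$ concentrated on pairs $(\xi,\eta)$ such that*
$$\phi(\xi')\ge\phi(\xi)+\eta\cdot(\xi'-\xi)-\delta\quad\text{for all }\xi'.\tag{2}$$
*Suppose both marginals of $\pi$ have density at most $1+\delta$ everywhere and at least $1-\delta$ on $B_{1/L}$. Then there is a quadratic form $Q$ with $0\le Q(\xi)\le C|\xi|^2$ and*
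$$|\phi(\xi)-Q(\xi)|\le C(\delta^\beta+|\xi|^3)\quad\text{on }\mathbb R^n.$$

**Proof.** *Step 1: the exact case.* Let $\psi\ge0$ be convex and lower semicontinuous, with $\psi(0)=0$. Suppose $\psi$ and its Legendre transform $\psi^*$ are finite near $0$. Suppose also that the graph of $\partial\psi$ carries a measure whose marginal densities are at most $1$, and equal to $1$ on a ball $B_a$. We claim that $\{\psi=0\}=\{0\}$. Constants in this step may depend on $\psi$ and $a$.

For $0<t\le1$, put $S_t=\{\psi\le t\}$ and $P_t=t(S_t-S_t)^\circ$. Then $B_{ct}\subset S_t\subset B_C$, so $P_t\subset B_C$. Fix $\theta\in(0,\frac12)$ such that $\theta S_t$ and $\theta P_t$ lie in $B_{a/2}$ for all such $t$.

Let $\bar\xi+\mathcal E$ be a John ellipsoid of $\theta S_t$. Since $0\le\psi\le t$ there,
$$\partial\psi(\bar\xi+\tfrac12\mathcal E)\subset2t\mathcal E^\circ\subset CP_t .$$
Comparing masses gives $|S_t|\le C|P_t|$.

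Suppose $\xi_1\ne0$ has maximal norm in $\{\psi=0\}$. Then $\max_{\xi\in S_t}\xi_1\cdot(\xi-\xi_1)\to0$ as $t\to0$. Fix $N$. For small $t$, every $\eta$ in
$$W_t=\theta P_t+[0,Nt]\,\xi_1$$
lies in $B_a$ and satisfies $\eta\cdot(\xi-\xi_1)<t$ on $S_t$. If $t<\psi(\xi)<\infty$, apply this at the point $\xi_1+t(\xi-\xi_1)/\psi(\xi)\in S_t$. We get $\eta\cdot(\xi-\xi_1)<\psi(\xi)$, so $\eta\notin\partial\psi(\xi)$.

All the mass of $W_t$ therefore comes from $S_t$, and $|W_t|\le|S_t|\le C|P_t|$. But $|\eta\cdot\xi_1|\le t$ on $P_t$, so $W_t$ contains at least $N|\xi_1|^2$ disjoint translates of $\theta P_t$. For large $N$ this is a contradiction.

*Step 2: an interior section.* There are $t_0,\delta_0>0$, depending on $n$ and $L$, such that $\Omega=\{\phi<t_0\}$ satisfies
$$\Omega\subset B_{1/L},\qquad\partial\phi(\Omega)\subset B_{1/L}.$$
Otherwise there are $\phi_k,\pi_k$ as in the lemma with $\delta_k\to0$, and points $\eta_k\in\partial\phi_k(\xi_k)$ with $\phi_k(\xi_k)\to0$ and $\max(|\xi_k|,|\eta_k|)\ge1/L$. Pass to limits $\phi_\infty,\pi_\infty,\xi,\eta$ along a subsequence. Step 1 applies to $\phi_\infty$ and to $\phi_\infty^*$. It gives $\{\phi_\infty=0\}=\{0\}$ and $\partial\phi_\infty(0)=\{0\}$. Hence $\xi=\eta=0$, a contradiction.

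*Step 3: comparison.* Note that $B_{t_0/L}\subset\Omega$. Let $w$ solve the Dirichlet problem above in $\Omega$. Put $\psi=\phi-t_0$, $\tau=\sqrt\delta$ and $w_\pm=(1\pm\tau)w$. Define
$$d_+=(w_+-\psi)_+,\qquad d_-=(\psi-w_-)_+$$
in $\Omega$, and extend both by zero.

Suppose $d_+(\xi)>0$, and let $\ell$ be the tangent plane of $w_+$ at $\xi$, with slope $\eta$. The concave function $\ell-\psi$ is positive at $\xi$ and nonpositive on $\partial\Omega$. Hence $\ell-\psi\le d_+$ everywhere, and its maximum is attained in $\Omega$. In particular $\eta\in B_{1/L}$. If $(\xi',\eta)$ satisfies (2), then
$$d_+(\xi)-\delta\le(\ell-\psi)(\xi')\le d_+(\xi').$$
Integrate against $\pi$ and change variables by the injective map $\eta=Dw_+(\xi)$. This gives
$$(1-\delta)(1+\tau)^n\int(d_+-\delta)_+\le(1+\delta)\int d_+ .$$

Next suppose that $(\xi',\eta)$ satisfies (2) and $d_-(\xi')>\delta$. The affine function $\ell=\psi(\xi')-\delta+\eta\cdot(\,\cdot-\xi')$ lies below $\psi$. Thus $\ell-w_-$ is positive at $\xi'$ and nonpositive on $\partial\Omega$. At its maximum point $\xi\in\Omega$ we have $Dw_-(\xi)=\eta$ and $d_-(\xi)\ge d_-(\xi')-\delta$. Integrating against $\pi$ gives
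$$(1-\delta)\int(d_--\delta)_+\le(1+\delta)(1-\tau)^n\int d_- .$$

Since $\int(d_\pm-\delta)_+\ge\int d_\pm-\delta|\Omega|$, these inequalities yield $\int d_\pm\le C\sqrt\delta$. Therefore $\|\psi-w\|_{L^1(\Omega)}\le C\sqrt\delta$. Both functions are uniformly Lipschitz on $B_{t_0/2L}$, so
$$|\phi-(w+t_0)|\le C\delta^{2\beta}\quad\text{on }B_{t_0/2L}.$$
As $\phi\ge0=\phi(0)$, it follows that $|w(0)+t_0|\le C\delta^{2\beta}$ and $|Dw(0)|\le C\delta^\beta$. Take $Q(\xi)=\frac12D^2w(0)\xi\cdot\xi$. Taylor's formula proves the estimate on $B_{t_0/2L}$, and outside this ball it is trivial. ∎

## 3. Local hypotheses and a normal form

In Sections 3–6, $2<m\le4$ and $\alpha=(m-2)/2\in(0,1]$. The local results also apply when $X$ and $Y$ are compact manifolds, with balls taken in charts.

Call $z_*=(x_*,y_*)\in\Gamma$ *admissible* if the following conditions hold.

**(L1)** The function $\Phi$ is $C^2$ near $\hat z_*$, and $\Phi_u>0$, $\Phi_v>0$, $\det M\ne0$ there. The matrix $N=\Phi_{\mathbf{xy}}$ is $C^{0,\alpha}$ and satisfies
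$$|N(\mathbf x,\mathbf y)-N(\mathbf x',\mathbf y)-N(\mathbf x,\mathbf y')+N(\mathbf x',\mathbf y')|\le C|\mathbf x-\mathbf x'|^\alpha|\mathbf y-\mathbf y'|^\alpha.\tag{3}$$

**(L2)** The function $u$ extends to a semiconvex function near $x_*$. For $z=(x,y)\in\Gamma$ with $x$ near $x_*$, one can choose $p(z)\in\partial u(x)$ so that, along sequences in $\Gamma$ with $x_k\to x_*$,
$$p(z_k)\to p_*:=-(\Phi_x/\Phi_u)(\hat z_*)\quad\Longleftrightarrow\quad y_k\to y_* .$$
The symmetric statement holds for $v$.

**(L3)** Condition (A3) holds at boundary points near $x_*$ and $y_*$. This is void if $z_*\in X\times Y$.

**Lemma 3.1.** *Under (A1)–(A2), every $z_*\in\Gamma$ satisfies (L1)–(L2).*

**Proof.** Let $s\le t$ be the two distances in (3). The left side is at most $Cs^{2\alpha}$ if $2\alpha\le1$, and at most $Cst^{2\alpha-1}$ otherwise. Both are bounded by $C(st)^\alpha$.

For $z=(x,y)\in\Gamma$, solve $\Phi(x',\varphi_z(x'),y,v(y))=0$ for $x'$ near $x$, with $\varphi_z(x)=u(x)$. By compactness, the radius of definition and the $C^2$ bounds of $\varphi_z$ are uniform. Since $F\ge0$ and $u$ is uniformly continuous, $u\ge\varphi_z$ in a uniform neighborhood of $x$ in $\overline X$. Hence
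$$u(x')\ge u(x)+p(z)\cdot(x'-x)-C|x'-x|^2\qquad(x'\in\overline X).$$
The supremum of the right side over $z\in\Gamma$ is a semiconvex extension of $u$, and $p(z)\in\partial u(x)$. The equivalence in (L2) follows from (A2), continuity of $p$ and compactness of $\Gamma$. ∎

Fix an admissible pair $z_*$. All statements below have symmetric versions with $x$ and $y$ exchanged, which we use without comment.

**Lemma 3.2.** *There are balls $B=B_\rho(x_*)$ and $B^*=B_\rho(y_*)$, with $\rho\le1$, such that the following holds uniformly for $z_0=(x_0,y_0)\in\Gamma\cap(B\times B^*)$. There are bi-Lipschitz coordinates $\xi$ on $B$ and $\eta$ on $B^*$, vanishing at $x_0$ and $y_0$, and functions $a(x),b(y)\in[\frac12,2]$, such that*
$$F(x,y)=a(x)b(y)\big[U(\xi)+V(\eta)-\xi\cdot\eta+e(\xi,\eta)\big].\tag{4}$$
*Here $U=F(\cdot,y_0)/a$, $V=F(x_0,\cdot)/b$, and*
$$|e|\le C(|\xi||\eta|)^{1+\alpha},\qquad|e|\le\tfrac14|\xi||\eta|.\tag{5}$$
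*Moreover $|a-1|\le C|x-x_0|$ and $|b-1|\le C|y-y_0|$. For some matrix $E$ with $|E^{\pm1}|\le C$, we have almost everywhere*
$$|D\xi-\mathrm{Id}|\le C|x-x_0|^\alpha,\qquad|D\eta-E|\le C|y-y_0|^\alpha.\tag{6}$$

**Proof.** Write $\hat z_0=(\mathbf x_0,\mathbf y_0)$. Consider the row vector $\mathbf a(\mathbf x)=(\Phi,\Phi_{\mathbf y})(\mathbf x,\mathbf y_0)$ and the column vector $\mathbf b(\mathbf y)=(\Phi,\Phi_{\mathbf x})(\mathbf x_0,\mathbf y)$. Both are $C^{1,\alpha}$. Put
$$\Pi(\mathbf x,\mathbf y)=\mathbf a(\mathbf x)\,M(\hat z_0)^{-1}\,\mathbf b(\mathbf y).$$
The value and first derivatives of $\mathbf a$ at $\mathbf x_0$ are the rows of $M(\hat z_0)$. Hence $\Phi-\Pi$ and its $\mathbf x$-gradient vanish on $\{\mathbf x=\mathbf x_0\}$. Likewise $\Phi-\Pi$ and its $\mathbf y$-gradient vanish on $\{\mathbf y=\mathbf y_0\}$. So $(\Phi-\Pi)_{\mathbf{xy}}$ vanishes on both sets, and it satisfies (3). Integrating,
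$$|\Phi-\Pi|\le C\big(|\mathbf x-\mathbf x_0||\mathbf y-\mathbf y_0|\big)^{1+\alpha}.$$

Since $M$ is invertible, an element of the span of the entries of $\mathbf a$ is determined by its 1-jet at $\mathbf x_0$, and every 1-jet occurs. Choose the following basis of this span:

* $a_0$ has the 1-jet of the constant $1$;
* $a_i$ has the 1-jet of $(x-x_0)_i$, for $1\le i\le n$;
* $a_{n+1}=\Phi(\cdot,\mathbf y_0)$.

This is a basis because $\Phi_u>0$. Choose $b_0,\dots,b_{n+1}$ in the same way, and write $\Pi=\sum c_{ij}a_ib_j$. The matrix $(c_{ij})$ and its inverse are uniformly bounded.

Setting $\mathbf x=\mathbf x_0$ gives $c_{0j}=\delta_{j,n+1}$. Setting $\mathbf y=\mathbf y_0$ gives $c_{i0}=\delta_{i,n+1}$. Thus $E=-(c_{ij})_{1\le i,j\le n}$ has the same determinant as the full matrix, up to sign, and
$$\Pi=a_{n+1}\,b+a\,b_{n+1}-a'\cdot Eb'.$$
Here $a'=(a_1,\dots,a_n)$, $b'=(b_1,\dots,b_n)$, $a=\sum_{i\le n}c_{i,n+1}a_i$ and $b=\sum_jc_{n+1,j}b_j$. In particular $a(\mathbf x_0)=b(\mathbf y_0)=1$.

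Evaluate these functions on the Lipschitz graphs of the extended $u$ and $v$, and set $\xi=a'/a$ and $\eta=Eb'/b$. The derivative of $a'/a$ at $\mathbf x_0$ is $(\mathrm{Id},0)$, and that of $Eb'/b$ at $\mathbf y_0$ is $(E,0)$. This gives (6). All remaining assertions follow for small $\rho$. ∎

We identify points with their coordinates, and put $\mathcal X=\xi(\overline X\cap B)$ and $\mathcal Y=\eta(\overline Y\cap B^*)$. Call a point of $\overline X\cap B$ *blocked* if it lies in $\partial X$ or has a partner outside $B^*$.

**Lemma 3.3.** *There are $\rho'\in(0,\rho/10)$ and $C$ with the following property. Let*
$$z_0\in\mathcal N:=\Gamma\cap\big(B_{\rho'}(x_*)\times B_{\rho'}(y_*)\big),$$
*and let $x_1\in B_{2\rho'}(x_*)$ be blocked, with coordinate $\xi_1$. Then there is a unit vector $\nu$ such that*
$$\nu\cdot(\xi-\xi_1)\le C\big(U(\xi)+|\xi|^{1+\alpha}+|\xi_1|^{1+\alpha}\big)\qquad(\xi\in\mathcal X).\tag{7}$$

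**Proof.** By (6), it suffices to find $\nu$ with $\nu\cdot(x-x_1)\le C(F(x,y_0)+|x-x_1|^2)$. For $x_1\in\partial X$, this follows from (L3).

Suppose instead that $z_1=(x_1,y_1)\in\Gamma$ with $y_1\notin B^*$. By (L2), there is $c>0$ such that $|p(z_1)-p_*|\ge c$ whenever $\rho'$ is small. Taylor's formula, semiconvexity and $F(x_1,y_0)\ge0$ give
$$F(x,y_0)\ge\big(\Phi_x+\Phi_u\,p(z_1)\big)\cdot(x-x_1)-C|x-x_1|^2,$$
where the derivatives are evaluated at $(x_1,u(x_1),\mathbf y_0)$. There $-\Phi_x/\Phi_u$ is close to $p_*$. So the vector in parentheses has length bounded below, and we normalize it. ∎

## 4. The main estimate

Let $r>0$ and $\lambda\ge1/\rho'$. A pair $z_0\in\Gamma\cap(B\times B^*)$ is *$(r,\lambda)$-good* if $B_{1/\lambda}(x_0)\subset X$, $B_{1/\lambda}(y_0)\subset Y$, and on these balls
$$F(x,y_0)\le\lambda(r^2+|x-x_0|^2),\qquad F(x_0,y)\le\lambda(r^2+|y-y_0|^2).$$
This property persists when $r$ or $\lambda$ increases. Put
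$$\varepsilon=\varepsilon(r,\lambda)=\lambda^{m-1}r^{m-2}.$$
Let $\omega$ be a modulus of continuity for $f$ on $\overline X\cap B$ and for $g$ on $\overline Y\cap B^*$. Constants below may depend on the data fixed in Section 3, but not on $z_0$, $r$ or $\lambda$.

**Proposition 4.1.** *There are $\varepsilon_0,c_*>0$ and $C_*\ge1$ with the following property. Let $z_0\in\mathcal N$ be $(r,\lambda)$-good with $\varepsilon\le\varepsilon_0$. Put $\delta=C_*\big(\sqrt\varepsilon+\omega(C_*\sqrt\varepsilon)\big)$.*

*(i) Every $z_1\in\Gamma$ with $\min(|x_1-x_0|,|y_1-y_0|)\le c_*r$ satisfies $|z_1-z_0|\le C_*\lambda r$ and is $(r,C_*\lambda)$-good.*

*(ii) There is a quadratic form $Q$ with $0\le Q(\zeta)\le C_*\lambda|\zeta|^2$ and*
$$|F(x,y_0)-Q(x-x_0)|\le C_*\lambda\big(\delta^\beta r^2+|x-x_0|^3/r\big)\quad\text{for }|x-x_0|\le c_*r.$$
*The same holds for $F(x_0,\cdot)$.*

*(iii) The pair $z_0$ is $(\delta^{\beta/2}r,C_*\lambda)$-good.*

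**Proof.** Put $h=\lambda r^2$ and $R=\lambda r$, so that $\varepsilon=\lambda R^{2\alpha}$. Since $\lambda\ge1$ and $\alpha\le1$,
$$R\le R^\alpha\le\sqrt\varepsilon,\qquad R^2=\lambda h,\qquad R^{2+2\alpha}=\varepsilon h,\qquad\lambda^2h\le\lambda R^{1+\alpha}\le\varepsilon.\tag{8}$$

*Step 1: lower bounds.* By goodness, $B_{c/\lambda}\subset\mathcal X\cap\mathcal Y$, and on this ball
$$U(\xi)\le C(h+\lambda|\xi|^2),\qquad V(\eta)\le C(h+\lambda|\eta|^2).\tag{9}$$
Given $\xi\in\mathcal X$, take $\eta=c'\xi/\lambda$ with $c'$ small. From $F\ge0$, (5) and (9),
$$U(\xi)\ge(\tfrac34c'-Cc'^2)|\xi|^2/\lambda-Ch.$$
Since $1+\alpha\le2$, we obtain on all of $\mathcal X$
$$|\xi|^2\le C\lambda(h+U),\qquad|\xi|^{1+\alpha}\le CR^{1+\alpha}(1+U/h).\tag{10}$$
The same holds for $\eta$ and $V$. By (5) and (8),
$$|e|\le C\varepsilon\,(h+U)(h+V)/h\quad\text{on }\mathcal X\times\mathcal Y.\tag{11}$$

*Step 2: blocked points.* There are $c_1,C_1>0$ with the following property. If $\xi_1$ is blocked and $|\xi_1|^{1+\alpha}\le c_1/\lambda$, then $q\cdot\xi_1=1$ for some vector $q$ satisfying
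$$|q|\le C_1\lambda,\qquad q\cdot\xi\le2\big(1+U(\xi)/h\big)\quad\text{for all }\xi\in\mathcal X.\tag{12}$$

Indeed, Lemma 3.3 applies if $c_1$ is small. Take $\xi=c'\nu/\lambda$ in (7). By (8) and (9),
$$\lambda\,\nu\cdot\xi_1\ge c'-C(\varepsilon+c'^2+c'^{1+\alpha}+c_1)\ge c'/2,$$
on choosing first $c'$, and then $c_1$ and $\varepsilon_0$, small. Put $q=\nu/(\nu\cdot\xi_1)$ and $C_1=2/c'$. Now (7), (8) and (10) give
$$q\cdot\xi\le1+CC_1c_1+CC_1\varepsilon(1+U/h).$$
This proves (12) after decreasing $c_1$ and $\varepsilon_0$.

*Step 3: two almost polar bodies.* Let $\mathcal Q$ consist of all vectors satisfying (12), together with all vectors $\eta/(h+V(\eta))$ for $\eta\in\mathcal Y$. Define $\mathcal Q^*$ symmetrically. Then
$$h\,q\cdot q^*\le2\qquad(q\in\mathcal Q,\ q^*\in\mathcal Q^*).\tag{13}$$
If both vectors are of the first kind, this follows from $\lambda^2h\le\varepsilon$. If exactly one is, it is (12) or its symmetric version. If neither is, it follows from $\xi\cdot\eta\le U+V+|e|$ and (11).

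Define the closed convex sets
$$K=\tfrac18\mathcal Q^\circ,\qquad K^*=\tfrac18(\mathcal Q^*)^\circ.$$
By (13), $h\mathcal Q\subset16K^*$ and $h\mathcal Q^*\subset16K$. Since $K^\circ=8\,\overline{\operatorname{conv}}\,\mathcal Q$, we get
$$hK^\circ\subset128K^*,\qquad\{U\le h\}\subset32K,\qquad\{V\le h\}\subset32K^*.\tag{14}$$

By (10) and (12), every $q\in\mathcal Q$ has $|q|\le C/r$. If $0\ne\xi\in K$, apply $\xi\cdot\eta\le(h+V(\eta))/8$ with $\eta=cr\xi/|\xi|$ and use (9). These two observations give
$$B_{cr}\subset K\subset B_{CR},\tag{15}$$
and the same holds for $K^*$.

*Step 4: these bodies contain no blocked points.* Let $\xi=\xi_1+\zeta$ with $\xi_1\in K$ and $|\zeta|<c_2/\lambda$. If $c_2$ and $\varepsilon_0$ are small, then $\xi$ lies in the coordinate range and $|\xi|^{1+\alpha}\le c_1/\lambda$, by (8) and (15). Every $q$ as in (12) satisfies
$$q\cdot\xi\le\tfrac18+C_1c_2<1.$$
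By Step 2, $\xi$ is not blocked. The connected set $K+B_{c_2/\lambda}$ contains $0$ and avoids $\partial X$. It therefore consists of points of $X$, and all their partners lie in $B^*$.

For any $\eta\in\mathcal Y$, (5), (8) and (10) give
$$|e(\xi_1+\zeta,\eta)|\le C\varepsilon(h+V(\eta))+C|\zeta||\eta|.\tag{16}$$
If $\eta$ is a partner of $\xi$, then
$$U+V=\xi\cdot\eta-e\le(\tfrac18+C\varepsilon)(h+V)+C|\zeta||\eta|\le\tfrac14(h+V)+C\lambda|\zeta|^2.$$
The last step uses (10) and Young's inequality. Thus
$$U(\xi_1+\zeta)+V(\eta)\le h+C\lambda|\zeta|^2.\tag{17}$$
In particular $U\le h$ on $K$, and $V\le h$ at every partner of a point of $K$.

*Step 5: normalization.* Restrict $\gamma$ to the pairs in $B\times B^*$ with $U\le h$ and $V\le h$, and write the restriction in the coordinates $(\xi,\eta)$. By (6), (8), (10) and Step 4, its first marginal has density at most $(1+\delta)f(x_0)$ everywhere, and at least $(1-\delta)f(x_0)$ on $K$. Its second marginal satisfies the same bounds with $g(y_0)/|\det E|$ and $K^*$. By (11), $|e|\le\delta h$ on $\{U\le h\}\times\{V\le h\}$.

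For an invertible matrix $A$, put
$$\tilde\xi=A\xi,\qquad\tilde\eta=h^{-1}A^{-T}\eta,\qquad\tilde U=U/h,\qquad\tilde V=V/h.$$
Let $\tilde K$ and $\tilde K^*$ be the images of $K$ and $K^*$. Choose $A$ so that a John ellipsoid of $\tilde K$ is a ball. Then multiply $A$ by a scalar so that the two reference densities become equal. Divide the transformed measure by their common value, and call the result $\pi$.

If $\tilde\xi,\tilde\xi'\in\tilde K$ and $\tilde\eta$ is a partner of $\tilde\xi$, then (4) gives
$$(\tilde\xi'-\tilde\xi)\cdot\tilde\eta\le\tilde U(\tilde\xi')-\tilde U(\tilde\xi)+2\delta\le2.$$
Let $\bar\xi+\mathcal E$ be a John ellipsoid of $\tilde K$. The partners of $\bar\xi+\frac12\mathcal E$ then lie in $4\mathcal E^\circ$. Comparing masses gives $|\mathcal E|\le C|\mathcal E^\circ|$. Since $|\mathcal E||\mathcal E^\circ|=|B_1|^2$, we obtain $|\tilde K|\le C(n)$. In the same way $|\tilde K^*|\le C(n)$.

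Now $0\in\tilde K$, and a John ellipsoid of $\tilde K$ is a ball. So $\tilde K\subset B_C$. By (14), $\tilde K^\circ\subset128\tilde K^*$, and hence $\tilde K^*\supset B_c$. A convex set of bounded volume that contains $B_c$ is bounded, so $\tilde K^*\subset B_C$. Then $\tilde K^\circ\subset B_C$, that is, $\tilde K\supset B_c$. Using (14) again, we find $L=L(n)$ with
$$B_{1/L}\subset\tilde K\subset\{\tilde U\le1\}\subset B_L,\qquad B_{1/L}\subset\tilde K^*\subset\{\tilde V\le1\}\subset B_L.\tag{18}$$
Together with (15), this gives $|A|\le C/r$.

*Step 6: conclusion.* Define
$$\phi(\tilde\xi)=\sup\{\tilde\xi\cdot\tilde\eta-\tilde V(\tilde\eta):\tilde V(\tilde\eta)\le1\}.$$
By (4), $\phi\le\tilde U+\delta$ on $\{\tilde U\le1\}$. If $(\tilde\xi,\tilde\eta)$ are partners with $\tilde U,\tilde V\le1$, then also
$$\phi(\tilde\xi')\ge\tilde U(\tilde\xi)+\tilde\eta\cdot(\tilde\xi'-\tilde\xi)-\delta\quad\text{for all }\tilde\xi'.$$
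Hence $|\phi-\tilde U|\le\delta$ on $\tilde K$, and all such pairs satisfy (2) with $2\delta$ in place of $\delta$. By (18), Lemma 2.1 applies. It gives a quadratic form $0\le\tilde Q\le C|\tilde\xi|^2$ with
$$|\phi-\tilde Q|\le C(\delta^\beta+|\tilde\xi|^3).\tag{19}$$

Put $Q(\xi)=h\tilde Q(A\xi)$. Then $0\le Q\le C\lambda|\xi|^2$, and
$$|U-Q|\le C\lambda(\delta^\beta r^2+|\xi|^3/r)\quad\text{on }B_{cr}.$$
Replacing $\xi$ by $x-x_0$ and $U$ by $F(\cdot,y_0)$ costs at most $Chr^\alpha\le C\delta h$. This proves (ii).

Statement (iii) follows from (ii) at distances at most $c_*r$ from $x_0$ or $y_0$, and from the assumed goodness at larger distances.

For (i), suppose by symmetry that $|x_1-x_0|\le c_*r$. Then $\xi_1\in K$ and $|\tilde\xi_1|\le Cc_*$. By Step 4, $y_1\in B^*$ and $V(\eta_1)\le h$. From (2) and (19), for $|\zeta|\le1$,
$$\tilde\eta_1\cdot\zeta\le\phi(\tilde\xi_1+\zeta)+2\delta\le C(\delta^\beta+|\tilde\xi_1|^2+|\zeta|^2).$$
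Thus $|\tilde\eta_1|\le C(c_*+\delta^{\beta/2})$. For small $c_*$ and $\varepsilon_0$, (18) gives $\eta_1\in K^*$. So $|z_1-z_0|\le CR$ by (15).

Step 4 now applies at both $\xi_1$ and $\eta_1$. It gives $B_{c/\lambda}(x_1)\subset X$ and $B_{c/\lambda}(y_1)\subset Y$. Also $V(\eta_1)-\xi_1\cdot\eta_1\le\delta h$, because $z_1\in\Gamma$. For $x\in B_{c/\lambda}(x_1)$ with coordinate $\xi_1+\zeta$, we obtain from (4), (16) and (17)
$$F(x,y_1)\le C(h+\lambda|\zeta|^2+R|\zeta|)\le C\lambda(r^2+|x-x_1|^2).$$
The bound for $F(x_1,\cdot)$ is symmetric. ∎

## 5. Regularity near good pairs

Let $\mathcal N'=\Gamma\cap\big(B_{\rho'/2}(x_*)\times B_{\rho'/2}(y_*)\big)$.

**Proposition 5.1.** *There is $\varepsilon_1>0$ with the following property. If $z_0\in\mathcal N'$ is $(r,\lambda)$-good and $\varepsilon(r,\lambda)\le\varepsilon_1$, then every pair in*
$$\Gamma_0=\{z_1\in\Gamma:\min(|x_1-x_0|,|y_1-y_0|)<c_*r\}$$
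*is regular.*

**Proof.** By Proposition 4.1(i) and (8), $\Gamma_0\subset\mathcal N$ if $\varepsilon_1$ is small, and every pair in $\Gamma_0$ is $(r,C_*\lambda)$-good.

Fix $\theta_0$ with $C_*^{m-1}\theta_0^{m-2}\le\frac12$. Choose $\varepsilon_1$ so small that $C_*^{m-1}\varepsilon_1\le\varepsilon_0$, and that $\delta^{\beta/2}\le\theta_0$ whenever $\varepsilon\le C_*^{m-1}\varepsilon_1$. We can then apply Proposition 4.1(iii) repeatedly at each pair in $\Gamma_0$. Each step replaces $(r',\lambda')$ by $(\theta_0r',C_*\lambda')$ and at least halves $\varepsilon$.

Thus $\delta\to0$. After finitely many steps, $\theta_0$ may be replaced by any prescribed smaller positive number. Consequently, for every $\tau>0$ there is $s_\tau>0$ such that
$$\text{every }z_1\in\Gamma_0\text{ is }(s,s^{-\tau})\text{-good for all }s<s_\tau.\tag{20}$$

For $\tau\le\alpha/(m-1)$ we have $\varepsilon(s,s^{-\tau})\le s^\alpha$. Apply Proposition 4.1(i) at $z_1\in\Gamma_0$. For small $s$ and all $z_2\in\Gamma$,
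$$\min(|x_2-x_1|,|y_2-y_1|)\le c_*s\quad\Longrightarrow\quad|z_2-z_1|\le C_*s^{1-\tau}.$$
So $x_1\in X$ and $y_1\in Y$ each have a unique partner, and partners of nearby points are nearby. Since $\Gamma_0$ is open in $\Gamma$, both of its projections are open. It is the graph of a homeomorphism between them, locally bi-Hölder with exponent $1-\tau$ for every small $\tau$. ∎

**Proof of Theorem 2.** If $z_0$ is regular, then $u$ and $v$ are $C^{1,a}$ near $x_0$ and $y_0$ for all $a<1$. Since $m/(m-1)<2$, the stated growth conditions hold.

Conversely, assume them and take $z_*=z_0$. Fix $\theta>0$ with $\theta^{m-1}\le\varepsilon_1$, and put $\lambda=\theta r^{-(m-2)/(m-1)}$. For small $r$, we have on $B_{1/\lambda}(x_0)$
$$F(x,y_0)\le\theta|x-x_0|^{\frac m{m-1}}\le\lambda(r^2+|x-x_0|^2),$$
and likewise in $y$. Thus $z_0$ is $(r,\lambda)$-good with $\varepsilon=\theta^{m-1}$, and Proposition 5.1 applies. The smoothness assertion follows from the next argument. ∎

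**Higher regularity.** Let $z_0$ be a regular pair, let $\Phi$ be $\mathcal C^m$ near $\hat z_0$, and let $f,g$ be Hölder near $x_0,y_0$. By the preceding proof, (20) holds in a neighborhood $\Gamma_0$ of $z_0$.

For the parameters $(s,s^{-\tau})$ with $\tau\le\alpha/(m-1)$, we now have $\delta^\beta\le s^{3a}$ for small $s$. Here $a\in(0,1)$ is independent of $\tau$. Choose also $\tau\le a/2$, and put $\ell=s^{1+a}$. By Proposition 4.1(ii), for each $z_1\in\Gamma_0$ the function $F(\cdot,y_1)$ differs from a quadratic polynomial on $B_\ell(x_1)$ by at most
$$Cs^{2+3a-\tau}\le C\ell^2s^{a/2}.$$
On this ball $F(\cdot,y_1)\le Cs^{-\tau}\ell^2$, and
$$u-\varphi_{z_1}=\frac{1+O(\ell)}{\Phi_u(\hat z_1)}\,F(\cdot,y_1).$$
The functions $\varphi_{z_1}$, defined as in Lemma 3.1, are uniformly $\mathcal C^m$. Hence, for some $\sigma>0$, the function $u$ is within $C\ell^{2+\sigma}$ of a quadratic polynomial on every small ball of radius $\ell$ near $x_0$. By Campanato's criterion, $u\in C^{2,\sigma}$ near $x_0$. The same holds for $v$.

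The equations $\Phi=0$ and $\Phi_x+\Phi_uDu=0$ have Jacobian $\pm\det M/\Phi_u\ne0$ with respect to $\mathbf y$. So $T$ is a $C^1$ function of $(x,u,Du)$. By symmetry, $T$ is a $C^1$ diffeomorphism. The identity $g(T)|\det DT|=f$ takes the standard form
$$\det\big(D^2u-\mathcal A(x,u,Du)\big)=\psi(x,u,Du)>0.$$
The matrix on the left equals $D^2(u-\varphi_z)(x)\ge0$, where $z=(x,Tx)$. The equation is therefore locally uniformly elliptic. For smooth data, Schauder estimates give smoothness. This proves the last two assertions of Theorem 1.

## 6. The size of the singular set

Let $\psi$ be convex, and let $\ell$ be a supporting affine function at $x_0$. Then
$$\sup_{B_s(x_0)}(\psi-\ell)\le C\int_0^{2s}t^{1-n}\,\Delta\psi\big(B_t(x_0)\big)\,dt.\tag{21}$$
Indeed, the integral is a constant multiple of the mean of $\psi-\ell$ on $\partial B_{2s}(x_0)$, and $\psi-\ell$ is nonnegative and subharmonic.

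Now let $\psi$ be semiconvex on $B$, and add a multiple of $|x|^2$ to make it convex. Apply (21) together with the weak-type maximal inequality for the measure $\Delta\psi$. For large $\lambda$, and for all $x_0\in B_{\rho'}(x_*)$ outside a set of measure $C/\lambda$, the function $\psi$ is differentiable at $x_0$ and
$$\psi(x)-\psi(x_0)-D\psi(x_0)\cdot(x-x_0)\le\lambda|x-x_0|^2,\qquad|p-D\psi(x_0)|\le\lambda|x-x_0|\tag{22}$$
whenever $|x-x_0|\le\rho'$ and $p\in\partial\psi(x)$. The second bound uses the fact that subgradients of a convex function on a ball are controlled by its oscillation on the doubled ball.

**Proposition 6.1.** *Every admissible pair $z_*$ has a neighborhood $\mathcal N''$ in $\Gamma$ with the following property. If $S$ is the projection to $\overline X$ of the singular pairs in $\mathcal N''$, then for small $s$*
$$|\{x\in X:\operatorname{dist}(x,S)<s\}|\le Cs^{\frac{m-2}{m-1}}.$$

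**Proof.** Apply (22) to $u$ and to the semiconvex function
$$\chi(x)=\max\Big(0,\ \sup_{x_1\in\partial X\cap B}\big[\nu(x_1)\cdot(x-x_1)-C_0|x-x_1|^2\big]\Big),$$
which vanishes on $X$. Let $\mathcal B$ be the union of the two exceptional sets. Define $\mathcal B^*$ symmetrically. Then $|\mathcal B|+|\mathcal B^*|\le C/\lambda$.

Let $z_0\in\mathcal N\cap(X\times Y)$ with $x_0\notin\mathcal B$ and $y_0\notin\mathcal B^*$. If $x_1\in\partial X$ is at a small distance $d$ from $x_0$, then
$$d/2\le\chi(x_1+d\nu(x_1))\le4\lambda d^2.$$
Hence $B_{1/8\lambda}(x_0)\subset X$ for large $\lambda$. Since $F(\cdot,y_0)$ has an interior minimum at $x_0$, Taylor's formula and (22) give $F(x,y_0)\le C\lambda|x-x_0|^2$ on this ball. The same holds in $y$. So there is $C_2$ such that $z_0$ is $(r,C_2\lambda)$-good for every $r>0$.

By (L2), there is $\rho''\in(0,\rho'/4)$ such that $z\in\mathcal N'$ whenever $z\in\Gamma$, $|x-x_*|<2\rho''$ and $|p(z)-p_*|<2\rho''$. Put
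$$\mathcal N''=\{z\in\Gamma:|x-x_*|<\rho'',\ |p(z)-p_*|<\rho''\}.$$
By (L2) again, this is a neighborhood of $z_*$.

Given a small $s$, put $r=s/c_*$ and choose $\lambda$ so that $\varepsilon(r,C_2\lambda)=\varepsilon_1$. Then $\lambda=cs^{-(m-2)/(m-1)}$. In particular $\lambda\to\infty$ and $\lambda s\to0$ as $s\to0$.

Let $z_0\in\Gamma\cap(X\times Y)$ satisfy $|x_0-x_1|<s$ for some singular $z_1\in\mathcal N''$. Suppose $x_0\notin\mathcal B$. By (22), $|p(z_0)-p(z_1)|\le\lambda s$, so $z_0\in\mathcal N'$. If also $y_0\notin\mathcal B^*$, then Proposition 5.1 would make $z_1$ regular.

Thus $x_0\in\mathcal B$ or $y_0\in\mathcal B^*$. Since $\gamma$ is concentrated on $\Gamma\cap(X\times Y)$,
$$\int_{X\cap\{\operatorname{dist}(\cdot,S)<s\}}f\le\int_{X\cap\mathcal B}f+\int_{Y\cap\mathcal B^*}g\le\frac C\lambda .$$
As $f$ is bounded below, the proposition follows. ∎

**Proof of Theorem 1.** Every pair in $\Gamma$ is admissible. Covering $\Gamma$ by finitely many neighborhoods $\mathcal N''$ gives (1). By a packing argument, each compact subset of $\Sigma_X$ is covered, for all small $r$, by $Cr^{\frac{m-2}{m-1}-n}$ balls of radius $r$, with $C$ independent of the subset. This gives the Hausdorff measure bound. Higher regularity was proved in Section 5. ∎

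## 7. Manifolds and optics

**Proof of Theorem 4.** We use the following standard facts [Mc, CMS]. The optimal plan is concentrated on the zero set $\Gamma$ of
$$F=u(x)+v(y)+\tfrac12d(x,y)^2\ge0,$$
where $u$ and $v$ are semiconvex in charts. If $(x,y)\in\Gamma$ and $t\mapsto\exp_x(tp)$, $0\le t\le1$, is a minimizing geodesic from $x$ to $y$, then $p$ is a subgradient of $u$ at $x$.

Suppose $(x_*,y_*)\in\Gamma$ and $y_*$ is not in the cut locus of $x_*$. Near this pair, $d^2$ is smooth with invertible mixed Hessian, and $p$ depends continuously on $(x,y)$. Since always $y=\exp_xp$, (L2) holds. So the pair is admissible with $m=4$. By Proposition 6.1 and a countable covering, the singular pairs off the cut locus project to a set of Hausdorff dimension at most $n-\frac23$. At regular pairs off the cut locus, the map is a smooth local diffeomorphism by Section 5.

It remains to bound the set of $x$ that have a partner $y$ in the cut locus of $x$. We prove a quantitative form of [CMS, Proposition 2.5]. In a chart, there are a vector $e$ and a constant $c>0$ such that, for small $s>0$,
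$$d(x+se,y)^2+d(x-se,y)^2-2d(x,y)^2\le-cs^{4/3}.\tag{23}$$

If there are two minimizing geodesics from $x$ to $y$, then $d(\cdot,y)^2$ has two distinct supergradients at $x$. The left side is then at most $-cs$ for suitable $e$.

Otherwise, the minimizing geodesic carries a nonzero Jacobi field vanishing at both ends. Let $o$ be its midpoint, and let $k\ne0$ be the value of the field at $o$. The function
$$H(x',o')=2d(x',o')^2+2d(o',y)^2$$
is smooth near $(x,o)$. It satisfies $H(x',o')\ge d(x',y)^2$, with equality at $(x,o)$. The second variation formula gives $H_{oo}(k,k)=0$, and $H_{xo}$ is invertible. Choose $e$ with $H_{xo}(e,k)=-1$. Odd-order terms cancel in Taylor's formula, so
$$H(x+se,o+tk)+H(x-se,o-tk)-2H(x,o)\le-2st+C(s^2+t^4).$$
Taking $t$ to be a small multiple of $s^{1/3}$ proves (23).

Now $u\ge-v(y)-\frac12d(\cdot,y)^2$, with equality at $x$. Hence
$$u(x+se)+u(x-se)-2u(x)\ge\tfrac c2s^{4/3}.$$
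Apply (21) to the convex function $\psi=u+C|\cdot|^2$. It gives
$$\limsup_{t\to0}\ t^{-(n-2/3)}\,\Delta\psi(B_t(x))>0.$$
For a Radon measure, the set of such points has $\sigma$-finite $\mathcal H^{n-2/3}$ measure [Ma, Theorem 6.9]. The same argument applies in the target. The two closed sets of the theorem are the complements of the projections of the regular pairs off the cut locus. ∎

**Proof of Theorem 5.** Let $\Lambda=(P-Z)/|P-Z|$, so that $D_Pc=-D_Zc=\Lambda-\kappa e_{n+1}$. Put
$$\Phi(x,u,y,v)=\sigma_1\,c\big((x,\sigma_2u),P(y)\big)+v.$$
Here $\sigma_1=1$ for the minimizing definition and $\sigma_1=-1$ for the maximizing one. The sign $\sigma_2=\pm1$ is chosen so that $\Phi_u=\sigma_1\sigma_2(\kappa-\Lambda_{n+1})>0$. Set
$$u=\sigma_2w,\qquad v(y)=-\min_{x\in\overline X}\sigma_1\,c\big((x,w(x)),P(y)\big).$$
Then $F\ge0$, and every point of $\overline X$ has a partner.

Since $c$ is smooth and $P$ is $C^2$, the function $\Phi$ is $C^2$, its mixed Hessian is Lipschitz, and (3) holds with $\alpha=1$. Moreover,
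$$|\det M|=\big|\det(\Lambda-\kappa e_{n+1},\,\partial_{y_1}\Lambda,\dots,\partial_{y_n}\Lambda)\big|.$$
By transversality, the vectors $\partial_{y_j}\Lambda$ span $\Lambda^\perp$. Also $(\Lambda-\kappa e_{n+1})\cdot\Lambda=1-\kappa\Lambda_{n+1}>0$. Hence $\det M\ne0$, and (L1) holds.

We next check (A2). The pair $(x,p)$ determines $Z=(x,w(x))$ and the direction of the nonzero vector $\Lambda-\kappa e_{n+1}$. Since $\kappa\le1$, this determines $\Lambda$. It then determines $y$, because the ray meets the target only once.

The pair $(y,p^*)$ determines the component of $\Lambda$ tangent to the target. By transversality, the connected set $\overline X\times I$ lies on one side of the tangent plane, so $\Lambda$ is determined. Finally, the identity $|Z-P|(1-\kappa\Lambda_{n+1})=-\sigma_1v(y)$ determines $Z$.

The proof of Lemma 3.1 now gives (L2). It also shows that almost every $x$ has a unique partner $T(x)$. The measure $\gamma=(\mathrm{id},T)_\#(f\,dx)$ has the required marginals. Every pair is therefore admissible with $m=4$, and Sections 5 and 6 apply. ∎

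## 8. Sharpness

**Proof of Theorem 3.** Given $x$, the components of $D_xc$ determine $y_2,\dots,y_n$, and then $y_1$. Given $y$, the components of $D_yc$ determine $x_i$ for $i\ne2$, and then $x_2$. This triangular structure gives both twist conditions and $|\det c_{xy}|=1$.

It suffices to treat $n=2$. For $n>2$, multiply the domain by $(0,1)^{n-2}$ and the map by the identity.

*A family of exact solutions.* Let $W(a,b)\in\mathcal C^{m+2}(\mathbb R^2)$ have compact support. Suppose that
$$\mu:=1+W_{aabb}\ge0,$$
and that $\{\mu=0\}$ contains no horizontal or vertical segment. Put
$$\psi=\Delta W,\qquad G=\tfrac12b^2+W_{aa},\qquad H=\tfrac12a^2+W_{bb}.$$
Then $G_{bb}=H_{aa}=\mu$, and
$$c(x,y)=\tfrac12x_2^2+\tfrac12y_1^2+\big[G(x_1,y_2)-x_2y_2\big]+\big[H(x_1,y_2)-x_1y_1\big].$$
Define
$$u(x)=\sup_b\big[x_2b-G(x_1,b)\big]-\tfrac12x_2^2,\qquad v(y)=\sup_a\big[ay_1-H(a,y_2)\big]-\tfrac12y_1^2.$$
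Then $u+v+c\ge0$. Equality holds exactly when $x=P(a,b)$ and $y=Q(a,b)$ for some $(a,b)$, where
$$P(a,b)=(a,G_b(a,b)),\qquad Q(a,b)=(H_a(a,b),b).$$

Both $P$ and $Q$ are $C^1$ homeomorphisms of $\mathbb R^2$ with Jacobian $\mu$. Both equal the identity outside a compact set. So $T=Q\circ P^{-1}$ preserves Lebesgue measure and maps a large disc $X$ onto itself. Its graph is the zero set of $u+v+c$, so it is the unique optimal map.

*Prescribing the zeros of $\mu$.* Let $\mu_0\in\mathcal C^{m-2}_{\rm loc}(\mathbb R)$ be nonnegative, with nowhere dense zero set $Z\subset[0,1]$. Choose:

* $\Theta$ with $\Theta''''=\mu_0$;
* $\chi\in C_c^\infty(\mathbb R)$ with $\chi''=1$ on $[-2,2]$ and $|\chi''|<1$ elsewhere;
* $\zeta\in C_c^\infty(\mathbb R^2)$ with $\zeta=1$ on $[-3,3]^2$.

For small $\tau>0$, put
$$W(a,b)=-\chi(a)\chi(b)+\tau\,\zeta(a,b)\,\Theta(a+b).$$
On $[-3,3]^2$ we have $\mu=1-\chi''(a)\chi''(b)+\tau\mu_0(a+b)$. Outside this square, $\mu$ is bounded below by a positive constant. Thus $\mu\ge0$, and $\mu$ vanishes exactly on $\{(a,b)\in[-2,2]^2:a+b\in Z\}$. On $[-2,2]^2$,
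$$G_b(a,b)=k(a)+\tau\Psi(a+b),\qquad\Psi(t)=\int_0^t\mu_0,$$
for some $C^1$ function $k$.

Suppose also that $\mu_0(t)\le C\operatorname{dist}(t,Z)^{m-2}$ near $Z$. If $|a|<1$ and $a+b\in Z$, then for small $s$
$$|P(a,b+s)-P(a,b)|\le C|s|^{m-1},\qquad|Q(a,b+s)-Q(a,b)|\ge|s|.$$
So $T$ is not Hölder at $P(a,b)$ with any exponent above $1/(m-1)$. Therefore
$$\Sigma_X\supset\{(a,\,k(a)+\tau t):|a|<1,\ t\in\Psi(Z)\}.\tag{24}$$
The set on the right has Hausdorff dimension $1+\dim_H\Psi(Z)$.

*Part (a).* Let $Z\subset[0,1]$ be the symmetric Cantor set obtained by removing, at stage $j$, $2^{j-1}$ central intervals of length $\ell_j=c\,2^{-j}j^{-2}$. Here $c$ is chosen so that $\sum_j2^{j-1}\ell_j=1$. Fix a smooth function $\vartheta$ that is positive on $(0,1)$ and zero elsewhere. On a removed interval $(t_0,t_0+\ell_j)$, put
$$\mu_0(t)=j^{-1}\ell_j^{\,m-2}\,\vartheta\big((t-t_0)/\ell_j\big).$$
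Put $\mu_0=0$ on $Z$. Outside $[0,1]$, take $\mu_0$ smooth, positive, and flat at $0$ and $1$.

The bumps live on disjoint intervals, and those of stage $j$ have $\mathcal C^{m-2}$ norm at most $C/j$. Hence $\mu_0\in\mathcal C^{m-2}_{\rm loc}$, and $\mu_0\in C^{m-2}$ if $m$ is an integer. The required bound near $Z$ also holds.

The set $\Psi(Z)$ is a symmetric Cantor set whose $2^j$ intervals of stage $j$ have length
$$\Big(\int\vartheta\Big)\sum_{i>j}2^{i-j-1}\,i^{-1}\ell_i^{\,m-1}=2^{-(m-1)j+o(j)}.$$
By the mass distribution principle, $\dim_H\Psi(Z)=1/(m-1)$. Now (24) proves (a).

*Part (b).* Take $\mu_0(t)=t^2$ and $m=4$. Then $\psi$ is smooth, and $\mu\ge c\min(1,(a+b)^2)$. Integrating this bound along vertical and horizontal lines shows that $P^{-1}$ and $Q^{-1}$ are locally $C^{0,1/3}$. Hence so are $T$ and $T^{-1}$. By (24), $\Sigma_X$ contains a curve. ∎

The example in (b) is akin to the classical Heinz–Lewy examples for planar Monge–Ampère type equations; see [S].
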